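\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{conj}[thmintro]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fdeg}{\mathrm{fdeg}}
\newcommand{\LG}{{}^L G}
\newcommand{\B}{\mathfrak B}
\newcommand{\F}{\mathcal F}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

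\begin{document}

\title{On formal degrees and the number of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mc G$ be a simply connected semisimple group over the function field of a curve over
$\mathbb F_q$, in any characteristic. Through the trace formula, the formal degree conjecture
of Hiraga, Ichino and Ikeda predicts how many global Langlands parameters of $\mc G$ have given
local components $\phi_s$. Up to a volume, the answer should be the product of the numbers
$|\gamma(0,\Ad\circ\phi_s,\psi)|/|S_{\phi_s}|$.

We prove this asymptotically over $\mathbb F_{q^n}$, up to a bounded integer factor, for
parameters with Zariski dense image whose inertial types have finite centralizers. We also
establish a Lang--Weil estimate for the number of such parameters with arbitrary finite local
monodromy, tame or wild.
\end{abstract}

\maketitle
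\tableofcontents

\section*{Introduction}

Let $\mc G$ be a simply connected semisimple group over a non-archimedean local field, with
dual group $G^\vee$. The first numerical invariant of an irreducible square-integrable
representation $\pi$ is its formal degree. It is expected to be visible in the enhanced
L-parameter $(\phi,\rho)$ of $\pi$. Write $S_\phi$ for the centralizer of $\phi$ in $G^\vee$,
and let $\psi$ be an additive character of order 0.

\begin{conj}\textup{\cite[\S 1.4]{HII}}\label{conj:HII}
For the Haar measure determined by $\psi$,
\[
\fdeg(\pi)=\dim(\rho)\,|S_\phi|^{-1}\,|\gamma(0,\Ad\circ\phi,\psi)| .
\]
\end{conj}

Feng, Opdam and Solleveld \cite{FOS} proved this for unipotent representations. It is also
known for classical groups \cite{ILM,Beu1,Beu2}, for $G_2$ \cite{Tak}, for non-singular
supercuspidal representations \cite{Sch,Oha} and for the principal series \cite{Ric}. See
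\cite{Ana} for a transfer to positive characteristic. These proofs rest on an explicit
construction of the representations or on a relation with classical groups. Neither is
available for a general parameter of, say, $E_8$ in residue characteristic 2, 3 or 5.

For a wildly ramified parameter the dominant term in Conjecture \ref{conj:HII} is the
$\epsilon$-factor $q^{a/2}$, where $a$ is the Artin conductor of $\Ad\circ\phi$. We look for a
reason, valid for all groups and all primes, why $q^{a/2}/|S_\phi|$ is the correct mass of
$\phi$. A formal degree measures how often $\pi$ occurs in automorphic representations, so we
ask how often $\phi$ occurs in global parameters.

From now on $X$ is a smooth projective geometrically connected curve of genus $g$ over
$k=\mathbb F_q$, and $\mc G$ is a simply connected semisimple group over $K=k(X)$. We take
$G^\vee$ over $\overline{\mathbb Q}_\ell\cong\C$, with $\ell\nmid q$, and we write
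$k_n=\mathbb F_{q^n}$ and $K_n=k_nK$. Let $S$ be a finite set of places, outside of which the
Galois action on $G^\vee$ is unramified. For $s\in S$ we fix an inertial type
$\tau_s:\mathbf I_s\to\LG$ with finite image. Enlarging $k$, we assume that $S\subset X(k)$.

Let $\Phi_n(\tau)$ be the set of $G^\vee$-conjugacy classes of continuous L-homomorphisms
$\sigma:\mathbf W_{K_n}\to\LG$ such that:
\begin{itemize}
\item $\sigma$ is unramified outside $S$ and has inertial type $\tau_s$ at $s\in S$;
\item the Zariski closure of the image of the geometric Galois group contains $G^\vee$.
\end{itemize}
We put
\[
d=(2g-2)\dim\mc G+\sum\nolimits_{s\in S}a(\Ad\circ\tau_s).
\]

Here is the heuristic link with Conjecture \ref{conj:HII}, for split $\mc G$. By Arthur's
multiplicity formula, each $\sigma\in\Phi_n(\tau)$ should contribute one automorphic
representation that is generic at $S$ and spherical elsewhere. For large $g$ and compatible
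central characters, the central terms of the trace formula suggest that given discrete series
representations $\pi_s$ occur about
\begin{equation}\label{eq:heur}
|Z(\mc G)(K_n)|\;q^{n(g-1)\dim\mc G}\prod\nolimits_{s\in S}\fdeg(\pi_s)
\end{equation}
times. Inserting Conjecture \ref{conj:HII} in \eqref{eq:heur} gives a prediction about Galois
representations alone. In the case $d=0$, this line of thought led from \cite{GrRe,Gro} to the
Kloosterman sheaves of \cite{HNY}. Our main results establish the prediction, except for the
value of the integer in front.

\begin{thmintro}\label{thm:A}
After replacing $k$ by a finite extension, there is a periodic sequence of integers
$\kappa_n\geq0$ such that
\[
|\Phi_n(\tau)|=\big(\kappa_n+O(q^{-n/2})\big)\,q^{nd/2}.
\]
Moreover $\kappa_n\geq1$ whenever $\Phi_n(\tau)$ is nonempty.
\end{thmintro}

\begin{thmintro}\label{thm:B}
Suppose in addition that every $\tau_s$ has finite centralizer in $G^\vee$. For $s\in S$ let
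$\phi_s$ be a local L-parameter over $(K_n)_s$ which extends $\tau_s$. The number of
$\sigma\in\Phi_n(\tau)$ with local components $\phi=(\phi_s)_{s\in S}$ is
\[
\big(\kappa_n(\phi)+O(q^{-n/2})\big)\;q^{n(g-1)\dim\mc G}
\prod_{s\in S}\frac{|\gamma(0,\Ad\circ\phi_s,\psi)|}{|S_{\phi_s}|}.
\]
Here $\kappa_n(\phi)$ is a nonnegative integer, bounded independently of $n$ and $\phi$.
It is positive whenever at least one such $\sigma$ exists.
\end{thmintro}

Both theorems are unconditional. There is no restriction on the characteristic, on the genus
or on the wild ramification of $\mc G$ and $\tau$. In particular the wild inertia groups need
not map into tori.

We stress that we do not prove Conjecture \ref{conj:HII} itself. If \eqref{eq:heur} is the
correct order of magnitude for the number of parameters, then Theorem \ref{thm:B} forces the
conjectured value of $\prod_s\fdeg(\pi_s)$, up to a factor that stays bounded with $n$. That
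automorphic input is not established here. We also do not determine the integers $\kappa_n$,
and we do not treat local monodromy with a unipotent part.

The problem of counting $\ell$-adic local systems goes back to Drinfeld \cite{Dri}. Deligne
\cite{Del} conjectured that the answer resembles a Lefschetz formula, and Theorem \ref{thm:A}
gives the leading term of such a formula for the groups $\LG$. For $GL_m$, exact formulas with
no or tame ramification were found by Deligne--Flicker \cite{DeFl} and by Yu \cite{Yu1,Yu2,Yu3},
using the Langlands correspondence and the trace formula. A $p$-adic approach is taken in
\cite{Iso}. For general groups without ramification, automorphic functions are related to
parameters by geometric Langlands theory \cite{GLR}. Our proof uses no automorphic forms on
$\mc G$, and no ramified automorphic forms at all.\\

We pass to a Galois cover $Y\to X$ that kills the ramification, and to a large representation
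$V$ of $G^\vee$ (\S \ref{sec:par}). Our parameters then become a subset $\mc Z$ of the set of
irreducible local systems on $Y$, of a certain codimension $c$ in the sense of deformation
theory. The Hecke eigensheaves of Frenkel, Gaitsgory and Vilonen define a Fourier transform,
from perverse sheaves on the stack of vector bundles to functions of such local systems
(\S \ref{sec:back}). In \S \ref{sec:Pl} we prove an asymptotic Plancherel formula for it.
The commutative model for this is the work of Katz \cite{Kat2} and of
Forey--Fres\'an--Kowalski \cite{FFK}.

The main step is to find simple perverse sheaves whose transforms are supported on $\mc Z$ and
occupy exactly the degrees from $-c/2$ to $c/2$. We construct them in \S \ref{sec:fil}, by an
extremal argument in the spirit of Lusztig's truncated convolution \cite{Lus}, and we determine
their supports in \S \ref{par:comp}. They play the role of the irreducible components in the
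Lang--Weil theorem. The Plancherel formula then yields Theorem \ref{thm:A} in \S \ref{par:A}
and Theorem \ref{thm:B} in \S \ref{par:B}. In the appendix we derive the basic properties of
the Fourier transform.

\section{Background on Hecke eigensheaves}\label{sec:back}

We write $\Fr$ for the geometric Frobenius of $k$, and $Q=q^n$. Implied constants never depend
on $n$. Weights refer to a fixed isomorphism $\overline{\mathbb Q}_\ell\cong\C$. Cohomology,
local systems and morphisms of complexes are taken over $\bar k$.

Let $Y$ be a smooth projective geometrically connected $k$-curve of genus $g_Y\geq2$, with a
rational point $y_0$ and canonical bundle $\omega$. Let $V$ be a vector space of dimension $m$
and put $N=m^2(g_Y-1)+1$. Let $\B^\delta$ be the stack of vector bundles on $Y$ of rank $m$ and
degree $\delta+m(m-1)(g_Y-1)$, with the scalar automorphisms divided out \cite[\S 2.5]{Lys}. It
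is smooth of dimension $N$. We abbreviate $\B=\B^0$.

We work in the limit, over the quasi-compact open substacks, of the bounded constructible
derived categories. We call a complex pure if it comes from a pure complex of weight 0 over
some $k_n$. By the decomposition theorem \cite{BBD,Sun1}, a pure complex is a locally finite
direct sum of objects $\F[-i]$ with $\F$ pure, simple and perverse. (Splittings can be chosen
compatibly in the limit, because the Hom-spaces on each open have finite dimension.) We call
$\F$ a constituent of degree $i$.

Let $t_\F$ be the trace function of $\F$ on $\B(k_n)$. For pure perverse $\F$, the trace
function of the Verdier dual is $\overline{t_\F}$ \cite[\S 1.8]{Kat1}. With the trace formula
and the weight estimates of \cite{Sun2}, it follows that on a quasi-compact open substack
\begin{equation}\label{eq:orth}
\langle t_\F,t_{\F'}\rangle=\tr\big(\Fr^{-n}\,|\,\Hom(\F,\F')\big)+O(Q^{-1/2}).
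\end{equation}
In this inner product each point is weighted by the inverse order of its automorphism group.

A representation $W$ of $GL(V)^I$, with $I$ finite, defines a Hecke functor $H_W$ from
complexes on $\bigsqcup\B^\delta$ to complexes on $\bigsqcup\B^\delta\times Y^I$, see
\cite{MiVi} and \cite[\S 2]{Gai2}. We normalize it so that the trivial representation gives the
pullback. These functors are compatible with composition, with permutations of $I$ and with
restriction to diagonals. We use them in two ways:
\begin{itemize}
\item $H_{W,\mc L}(\mc K)=R\Gamma(Y^I,H_W(\mc K)\otimes\mc L)$, for a pure local system $\mc L$
on $Y^I$;
\item $D_W(\mc K)$, the restriction of $H_W(\mc K)$ to a given point of $Y^I(k)$.
\end{itemize}
Let $T$ be $D_W$, or $H_{W,\mc L}[|I|]$, or a summand of the latter defined by a finite group of
symmetries. Its left and right adjoint is obtained by dualizing $W$ and $\mc L$. For pure
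perverse $\F$, the complex $T\F$ is a summand of a projective direct image of a pure perverse
sheaf. So it is pure, and the relative hard Lefschetz theorem, for an invariant ample class,
shows:
\begin{equation}\label{eq:HL}
T\F\text{ has the same constituents in the degrees }i\text{ and }-i .
\end{equation}

For a rank $m$ local system $E$ on $Y$, let $W_E$ be the associated local system on $Y^I$. On
functions, $H_{W,\mc L}$ acts by an element of the spherical Hecke algebra. Its eigenvalue at a
Weil local system $E$ is the trace of Frobenius on $H^*(Y^I,W_E\otimes\mc L)$, and likewise for
the summands.

Let $\mc I_n$ be the set of isomorphism classes of irreducible rank $m$ local systems on
$Y_{\bar k}$ that are fixed by $\Fr^n$, and put $\mc I=\bigcup_n\mc I_n$. By \cite{Laf} the set
$\mc I_n$ is finite and its members admit Weil structures of weight 0. We note that
$\dim H^1(Y,\End E)=2N$ for $E\in\mc I$.

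\begin{thm}\label{thm:FGV}\textup{\cite{FGKV,FGV,Gai1}, \cite[\S 3]{Gai2}}
For $E\in\mc I$ there is a perverse sheaf $A_E$, simple on every $\B^\delta$ and natural with
respect to Frobenius, with the following properties.
\enuma{
\item There are isomorphisms $H_W(A_E)\cong A_E\boxtimes W_E$, natural in $W$ and compatible
with composition, permutations and diagonals.
\item $A_E$ is cuspidal. Its stalk vanishes at every bundle $\mc M_1\oplus\mc M_2$ with
$\mc M_i\neq0$ and $\Ext^1(\mc M_1,\mc M_2)=0$.
\item Up to shift and twist, the pullback of $A_E$ to the stack of pairs
$(\omega^{m-1}\hookrightarrow\mc M)$ is Laumon's complex \cite[\S 3.1]{FGV}. Its trace function
is the cusp form with the unramified Whittaker function of $E$.
}
\end{thm}

By (b), the $A_E|_\B$ vanish outside one quasi-compact open $\B_0\subset\B$. For $E\in\mc I_n$
we give $A_E$ a Weil structure of weight 0 over $k_n$. For a complex $\mc K$ on $\B$ we define a
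graded vector space
\[
\Psi_E(\mc K)=\Ext^*(A_E,\mc K)[N](N/2).
\]
Adjunction, Theorem \ref{thm:FGV}.a and the K\"unneth formula give
\begin{equation}\label{eq:PsiH}
\begin{aligned}
\Psi_E(H_{W,\mc L}\mc K)&=H^*(Y^I,W_E\otimes\mc L)\otimes\Psi_E(\mc K),\\
\Psi_E(D_W\mc K)&=W_{E,y}\otimes\Psi_E(\mc K),
\end{aligned}
\end{equation}
where $y$ is the point used for $D_W$. These identifications are natural in $\mc K$ and $W$.
They are compatible with permutations and with restriction to closed subvarieties of $Y^I$.
We call an object or a morphism \emph{null} if it is killed by $\Psi_E$ for all $E\in\mc I$.
A pure complex has only finitely many non-null constituents, for these must meet $\B_0$.

Let $P$ be the intersection complex of the closure of the point
$\mc M_0=\mc O\oplus\omega\oplus\dots\oplus\omega^{m-1}$ of $\B$. The next result is proved in
the appendix.

\begin{thm}\label{thm:Psi}
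Let $E\in\mc I_n$.
\enuma{
\item $\Psi_E(P)$ is one-dimensional and sits in degree 0.
\item For pure perverse $\F$, the space $\Psi^i_E(\F)$ is pure of weight $i$. It has the same
finite dimension as $\Psi_E^{-i}(\F)$, and it is zero for $|i|>N$.
\item On $\B(k_n)$ we have $\|t_{A_E}\|^2=\det\big(1-Q^{-1}\Fr^n\,|\,H^1(Y,\End E)\big)$.
\item Every $\xi\in H^1(Y,\End E)$ defines an endomorphism of degree 1 of the functor $\Psi_E$.
For a representation $W$ of $PGL(V)^I$, it acts on the tensor products \eqref{eq:PsiH} by the
Leibniz rule. Here $\xi$ acts on $H^*(Y^I,W_E\otimes\mc L)$ by cup product with
$\sum_{i\in I}\mr{pr}_i^*\xi$, via the derivative of $W$, and it acts on $W_{E,y}$ as zero.
}
\end{thm}

\section{Langlands parameters}\label{sec:par}

By Krasner's lemma there is a Galois cover $Y\to X$ over $\bar k$, of genus at least 2, over
which $\mc G$ splits and all the $\tau_s$ become trivial. Let $\Gamma$ be its group. We enlarge
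$k$ so that $Y$, the action of $\Gamma$ and the splitting of $\mc G$ are defined over $k$. We
also arrange that $Y(k)$ is nonempty and contains all ramification points and all points above
$S$. This is the finite extension in Theorem \ref{thm:A}.

We take $\LG=G^\vee\rtimes\Gamma$. Let $\tilde\Gamma$ be the Galois group over $\bar k(X)$ of
the maximal unramified extension of $\bar k(Y)$. It is an extension of $\Gamma$ by
$\pi_1(Y_{\bar k})$, and its inertia group at $y\in Y$ is the stabilizer $\Gamma_y$. By a
\emph{dense parameter} we mean a continuous homomorphism $\sigma:\tilde\Gamma\to\LG$ over
$\Gamma$ with Zariski dense image, up to $G^\vee$-conjugacy. We say that it has type $\tau$ if
its inertial types are the $\tau_s$ on $S$ and are trivial elsewhere. Since $G^\vee$ has trivial
centre, $\Phi_n(\tau)$ is the set of dense parameters of type $\tau$ that are fixed by $\Fr^n$.

\begin{lem}\label{lem:V}
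There is a faithful irreducible representation $V$ of $G^\vee$ such that $G^\vee$ is its own
normalizer in $PGL(V)$, and no proper closed subgroup of $G^\vee$ acts irreducibly on $V$.
\end{lem}
\begin{proof}
By Jordan's theorem, each simple factor $G_i^\vee$ has an irreducible representation $V_i$ on
which no finite subgroup acts irreducibly. Put $V'=\Lie G^\vee\oplus\bigoplus_iV_i$. Let $H$ be a
reductive subgroup with $\End_H(V')=\End_{G^\vee}(V')$. Then $\Lie H$ is an ideal and $H$ has
infinite image in every $G_i^\vee$, so $H=G^\vee$.

If $\lambda$ is sufficiently dominant, the multiplicity of a given irreducible representation
in $\End(V_\lambda)$ is the dimension of its zero weight space \cite{PRV}. That is nonzero,
because $G^\vee$ is adjoint. We take a regular $\lambda$ such that $\End(V_\lambda)$ contains
all the irreducible constituents of $\End(V')$, and such that no nontrivial diagram automorphism
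fixes $\lambda$. The second condition and Schur's lemma give the claim about the normalizer.
A closed subgroup that acts irreducibly on $V=V_\lambda$ is reductive, and it has no invariants
in the nontrivial constituents of $\End(V)$. By the above it equals $G^\vee$.
\end{proof}

We apply Section \ref{sec:back} to these $Y$ and $V$. Let $L=PGL(V)^\Gamma\rtimes\Gamma$, where
$(\gamma\cdot x)_\delta=x_{\gamma^{-1}\delta}$. We embed $\LG$ in $L$, by the identity on
$\Gamma$ and by $h\mapsto(\delta^{-1}(h))_{\delta\in\Gamma}$ on $G^\vee$. The variety
$\mc O=L/\LG$ is smooth and affine.

If an element of $L^\circ$ normalizes $\LG$, it normalizes $G^\vee$. By Lemma \ref{lem:V} it
then acts on $G^\vee$ by an inner automorphism, and by Schur's lemma it lies in $G^\vee$. Hence
\begin{equation}\label{eq:norm}
N_L(\LG)=\LG,\quad\text{and }\mc O^{\LG}\text{ is a single reduced point.}
\end{equation}

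For $E\in\mc I$, the projective local systems $(\delta^{-1})^*\mathbb PE$ with $\delta\in\Gamma$
form a $\Gamma$-equivariant $L^\circ$-local system on $Y$. Equivalently, they form a
homomorphism $\rho_E:\tilde\Gamma\to L$ over $\Gamma$, up to $L^\circ$-conjugacy.

Suppose that $\rho_E$ fixes a point $x\LG\in\mc O$, with $x\in L^\circ$. Then
$\sigma=x^{-1}\rho_Ex$ takes values in $\LG$, and
\begin{equation}\label{eq:E}
E\cong(V\circ\sigma)|_{\pi_1(Y_{\bar k})}\otimes\chi
\end{equation}
for a character $\chi$. As $E$ is irreducible, $\sigma$ is dense by Lemma \ref{lem:V}. By
\eqref{eq:norm} the fixed point is unique, so $E$ determines $\sigma$. It also determines
$\chi$, because $G^\vee$ has no nontrivial characters. Conversely \eqref{eq:E} implies that
$\rho_E$ is conjugate to $\sigma$, by Shapiro's lemma.

Let $\mc Z$ be the set of $E\in\mc I$ of the form \eqref{eq:E} with $\sigma$ of type $\tau$.
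By class field theory
\begin{equation}\label{eq:Pic}
|\mc Z\cap\mc I_n|=|\mr{Pic}^0_Y(k_n)|\,|\Phi_n(\tau)|
=Q^{g_Y}\big(1+O(Q^{-1/2})\big)\,|\Phi_n(\tau)| .
\end{equation}

For a representation $W$ of $L$ we abbreviate $H^*(W)=H^*(Y,W\circ\rho_E)^\Gamma$. When
$E\in\mc Z$ this makes sense for all representations of $\LG$, and $H^0(W)=W^{\LG}$. Consider
the tangent space $\mf n=\Lie L/\Lie G^\vee$ of $\mc O$. It has no invariants, so
$H^0(\mf n)=H^2(\mf n)=0$. We have $H^1(\Lie L)=H^1(Y,\mf{pgl}\,E)$, and
$\dim H^1(\Lie G^\vee)=d$ by the Grothendieck--Ogg--Shafarevich formula. Therefore
\begin{equation}\label{eq:c}
c:=\dim H^1(\mf n)=2N-2g_Y-d\qquad\text{for all }E\in\mc Z .
\end{equation}

Next we describe inertial types. For $y\in Y(k)$ let
$J_y=(L^\circ)^{\Gamma_y}\cong PGL(V)^{\Gamma y}$. A \emph{frame} at $y$ is a trivialization of
$\mathbb PE$ on the orbit $\Gamma y$. The frames form a $J_y$-torsor. A frame determines a
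representative of $\rho_E$ whose restriction to the inertia group is the inclusion
$\Gamma_y\subset\Gamma\subset L$. A fixed point $z=x\LG$ of $\rho_E$ then lies in
$\mc O^{\Gamma_y}$, and the inertial type of $\sigma$ is $\gamma\mapsto x^{-1}\gamma x$. Thus:
\begin{equation}\label{eq:type}
\text{the inertial type at }y\text{ and the orbit }J_yz\text{ determine each other.}
\end{equation}
Conjugation by $x$ identifies the centralizer of this type with the stabilizer of $z$ in $J_y$.
Comparing tangent spaces, we see that all $J_y$-orbits in $\mc O^{\Gamma_y}$ are open in it.
Hence they are closed in $\mc O$, and they are separated by $J_y$-invariant regular functions.\\

Finally we lift the spaces $H^*(W)$ to functors. For a representation $W$ of $L$, the pullback
of $H_W(\mc K)$ along $Y\to Y^\Gamma:y\mapsto(\delta^{-1}y)_\delta$ is $\Gamma$-equivariant.
Its fibre at $y\in Y(k)$ is a complex $D_W\mc K$, which is functorial in the restriction of $W$
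to $J_y$. We put
\[
C_W(\mc K)=R\Gamma\big(Y,H_W(\mc K)|_{\B\times Y}\big)^\Gamma .
\]
This is an endofunctor on $\B$, defined over $k$. An \emph{admissible functor} $T$ is a summand
of a composite $C_{W_1}\cdots C_{W_r}$, cut out by an idempotent combination of permutations of
equal factors. Let $T(E)$ be the corresponding summand of $\bigotimes_iH^*(W_i)$. Then
\[
\Psi_E(T\mc K)=T(E)\otimes\Psi_E(\mc K)\quad\text{and}\quad\Psi_E(TP)\cong T(E).
\]
An \emph{operation} is a natural transformation between admissible functors that is built, by
composition, juxtaposition and linear combination, from:
\begin{itemize}
\item $L$-linear maps and permutations;
\item the cup products $C_WC_{W'}\to C_{W\otimes W'}$;
\item the unit $\id\to C_{\C}$ and the evaluation $C_{\C}\to\id$ at $y_0$.
\end{itemize}

For $E\in\mc Z$ the degree zero part $T^0$ of $T(E)$ is a summand of $\bigotimes_iW_i^{\LG}$.
Neither it nor the effect of an operation on it depends on $E$. A \emph{marked functor} is a
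pair $(T,t)$ with $0\neq t\in T^0$. We write $(T,t)\succeq(T',t')$ if some operation $T\to T'$
sends $t$ to $t'$.

Since $\mc O$ is affine, there is a representation $W_0$ of $L$ such that the pointwise
stabilizer of $W_0^{\LG}$ is $\LG$. Let $v_1,\dots,v_r$ be a basis of $W_0^{\LG}$ and put
\[
W_1=\C\oplus W_0^{\oplus r},\qquad w=(1,v_1,\dots,v_r)\in W_1 .
\]
By \eqref{eq:norm} and Luna's criterion \cite{Lun}, every $\LG$-fixed vector has a closed
$L$-orbit. In particular $Lw$ is closed and isomorphic to $\mc O$.

\begin{lem}\label{lem:U}
There is a marked functor $(U,u)$ such that:
\enuma{
\item $\dim U^0=1$;
\item every marked functor $(T,t)$ satisfies $(U^j,u^{\otimes j})\succeq(T,t)$ for all large $j$;
\item $(U,u)\succeq(\id,1)$ and $(U,u)\succeq(C_{W_1}^c,w^{\otimes c})$;
\item $(C_{W_1}^i,w^{\otimes i})\succeq(U,u)$ for some $i$.
}
\end{lem}
\begin{proof}
Let $U_0$ be the antisymmetric part of $C_{W_0}^r$, marked by $v=v_1\wedge\dots\wedge v_r$.
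All its powers satisfy (a) and (d).

An element of $L$ that stabilizes the line $\C v\subset\bigwedge^rW_0$ stabilizes $W_0^{\LG}$.
So it normalizes $\LG$, and by \eqref{eq:norm} it lies in $\LG$. As $Lv$ is closed, there is an
invariant homogeneous polynomial $f$ of degree $e>0$ with $f(v)=1$. It follows that $\mc O$
embeds as a closed subvariety in the affine open $\{f\neq0\}$ of $\mathbb P(\bigwedge^rW_0)$.
Hence every regular function on $Lv$ extends to a homogeneous polynomial of degree $ej$, for all
large $j$.

Let $v'\in W^{\LG}$. By reductivity, the equivariant map $Lv\to W$ with $v\mapsto v'$ comes from
an $L$-linear map $(\bigwedge^rW_0)^{\otimes ej}\to W$. Composing with cup products, we obtain
an operation $U_0^{ej}\to C_W$ that sends $v^{\otimes ej}$ to $v'$. Taking products and linear
combinations, we see that $U_0^e$ satisfies (b). A high power of $U_0^e$ also satisfies (c).
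\end{proof}

\section{A Plancherel formula}\label{sec:Pl}

First we show that Hecke functors have the expected amplitude, up to null objects. This is a
variant of an exactness theorem of Gaitsgory \cite{Gai1}.

\begin{lem}\label{lem:exact}
Let $\F$ be a pure perverse sheaf on $\B$ and let $W$ be a representation of $L$. The non-null
constituents of $C_W\F$ have degree 0, 1 or 2. For a representation $R$ of $PGL(V)^I$, the
non-null constituents of $D_R\F$ have degree 0.
\end{lem}
\begin{proof}
Let $T=C_W[1]$ and $e=1$, or $T=D_R$ and $e=0$. Let $T'$ be the adjoint of $T$. Under $\Psi_E$,
both functors become the tensor product with a space in degrees $[-e,e]$.

Suppose that the lemma fails. By \eqref{eq:HL}, $T\F$ has a summand $\F_1[i_1]$ with $i_1>e$ and
$\Psi_E(\F_1)\neq0$ for some $E$. The inclusion is adjoint to a morphism
$T'\F_1\to\F[-i_1]$, and it factors through the image of that morphism under $T[i_1]$. So
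$\Psi_E$ does not kill that morphism. Perverse sheaves have no negative extensions, hence
$T'\F_1$ has a constituent $\F_2$ of degree $i_2\geq i_1$ with $\Psi_E(\F_2)\neq0$.

By \eqref{eq:HL} we can repeat this. After $r$ steps, $\F_r[-i_1-\dots-i_r]$ is a summand of the
$r$-fold composite $\cdots T'T\F$. Its image under $\Psi_E$ is nonzero. By Theorem
\ref{thm:Psi}.b that image lies in degrees $\geq ri_1-N$, and also in degrees $\leq re+N$.
For large $r$ this is absurd.
\end{proof}

For a pure perverse sheaf $\F$ over $k_n$ and $E\in\mc I_n$ we put
\[
\widehat\F(E)=\sum\nolimits_i(-1)^i\,\tr\big(\Fr^{-n}\,|\,\Psi_E^i(\F)\big),\qquad
\nu(E)=Q^{-N}\|t_{A_E}\|^{-2}.
\]
Verdier duality and Theorem \ref{thm:Psi}.c give
\begin{equation}\label{eq:hat}
\langle t_{A_E},t_\F\rangle=(-1)^NQ^{-N/2}\,\widehat\F(E),\qquad
\nu(E)=Q^{-N}\big(1+O(Q^{-1/2})\big),
\end{equation}
uniformly in $E$.

\begin{thm}\label{thm:Pl}
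Let $\F,\F'$ be perverse sheaves on $\B$ over $k_{n_0}$, pure of weight 0 and without null
constituents. For all multiples $n$ of $n_0$:
\[
\sum_{E\in\mc I_n}\overline{\widehat\F(E)}\;\widehat{\F'}(E)\,\nu(E)
=\tr\big(\Fr^{-n}\,|\,\Hom(\F,\F')\big)+O(Q^{-1/2}).
\]
\end{thm}
\begin{proof}
We use the spectral decomposition of $L^2(\B(k_n))$ \cite{MoWa1,MoWa2,Laf}. The Hecke
eigenvalues in it belong to Weil local systems $E=\bigoplus_iE_i\otimes[r_i]$. Here $E_i$ is pure
of weight 0, and $[r]$ is geometrically constant with Frobenius eigenvalues
$Q^{(r-1)/2},\dots,Q^{(1-r)/2}$. We call $E$ tempered if all $r_i$ equal 1. The geometrically
irreducible $E$ account for a subspace with orthogonal basis $\{t_{A_E}:E\in\mc I_n\}$. We write
$t=t^{\mr{irr}}+t^\perp$ for the resulting orthogonal decomposition of a function.

Let $\B_1\supset\B_0$ be a large quasi-compact open, and let $t,t'$ be $t_\F,t_{\F'}$ times the
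indicator function of $\B_1$. By \eqref{eq:hat} the sum in the theorem equals
$\langle t^{\mr{irr}},t'^{\,\mr{irr}}\rangle$. In view of \eqref{eq:orth}, it suffices to show
that
\begin{equation}\label{eq:perp}
\|t^\perp\|^2=O(Q^{-1/2}).
\end{equation}
The function $t_\F$ is a combination, with bounded coefficients, of the trace functions of the
$\Fr^n$-stable constituents of $\F$. So we may assume that $\F$ is simple.

Let $C=H_{\mf{sl}(V),\C}$. By Newton's identities, a fixed linear combination of the Schur
functors of $C$ of degree $j$, multiplied by $Q^{-j}$, acts on functions with eigenvalue
\[
p_j(E)=Q^{-j}\,\tr\big(\Fr^{nj}\,|\,H^*(Y,\mf{sl}\,E)\big).
\]
For a small fixed $\varepsilon>0$, let $\Pi$ be the Hecke operator with eigenvalue
\[
\Pi(E)=\det\big(1-Q^{-1}\Fr^n\,|\,(\mf{sl}\,E)_{y_0}\big)\,
\Big(1-\varepsilon\sum\nolimits_{j=1}^{m^2}p_j(E)^2\Big).
\]
The determinant is zero for non-tempered $E$, and it is $1+O(Q^{-1})$ for tempered $E$.

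For tempered $E$, the number $p_j(E)$ is, up to $O(Q^{-1/2})$, the $j$-th power sum of the
eigenvalues of $\Fr^n$ on $H^2(Y,\mf{sl}\,E)(1)$. These form a multiset of fewer than $m^2$ points
of the unit circle, stable under conjugation. It is empty if and only if $E$ is geometrically
irreducible. Otherwise its first $m^2$ power sums do not all vanish, and by compactness the sum
of their squares is bounded away from zero. Hence there is an $\eta>0$ with
\begin{equation}\label{eq:upper}
\|\Pi t\|^2\leq\|t^{\mr{irr}}\|^2+(1-\eta)\|t^\perp\|^2+O(Q^{-1/2})
=1-\eta\|t^\perp\|^2+O(Q^{-1/2}).
\end{equation}

On the other hand, $\Pi t_\F-t_\F$ is a fixed linear combination of functions
$Q^{-i-2j}\,t_{T\F}$ with $i+j>0$. Here $T$ is a summand of $D_{\wedge^i\mf{sl}(V)}C^{2j}$.
Choose $E\in\mc I$ with $\Psi_E(\F)\neq0$. Then $\Psi_E(T\F)$ is the tensor product of
$\Psi_E(\F)$ with a space in degree $2j$. Comparing extreme degrees, we see that $\F$ can occur
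in $T\F$ only in degree $2j$. By purity its coefficient in $t_{T\F}$ is $O(Q^j)$.

So on $\B_0$ the function $\Pi t_\F$ is a combination of the trace functions of finitely many
distinct simple perverse sheaves of weight 0, in which $t_\F$ has coefficient $1+O(Q^{-1})$.
By \eqref{eq:orth} the Gram matrix of these functions is the identity up to $O(Q^{-1/2})$.
Whatever the other coefficients are, the squared norm of $\Pi t_\F$ on $\B_0$ is therefore at
least $1-O(Q^{-1/2})$.

We take $\B_1$ so large that $\Pi t=\Pi t_\F$ on $\B_0$. This can be done independently of $n$.
Then $\|\Pi t\|^2\geq1-O(Q^{-1/2})$, which together with \eqref{eq:upper} proves
\eqref{eq:perp}.
\end{proof}

\section{The perverse filtration}\label{sec:fil}

In this section we fix $E\in\mc Z$. For an admissible functor $T$ we filter $T(E)=\Psi_E(TP)$
by the graded subspaces
\[
\Fil_iT(E)=\Psi_E({}^p\tau_{\leq i}TP).
\]
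This filtration has three properties.
\begin{enumerate}[(F1)]
\item It is preserved by all operations.
\item The $i$-th quotient is $\Psi_E({}^pH^i(TP))[-i]$. Its degrees are symmetric about $i$ and
lie in $[i-N,i+N]$.
\item $\Fil_i(T'T)(E)\subset T'(E)\otimes\Fil_iT(E)$.
\end{enumerate}
The first is clear and the second is Theorem \ref{thm:Psi}.b. For the third, write
$TP=\mc K_{\leq i}\oplus\mc K_{>i}$. By Lemma \ref{lem:exact}, all constituents of
$T'\mc K_{>i}$ of degree $\leq i$ are null.

The \emph{level} of a marked functor $(T,t)$ is the least $i$ with $t\in\Fil_iT(E)$. It is
monotone for $\succeq$ by (F1), and it is at most $N$ by (F2). Let $b$ be the largest level that
occurs. Our aim is to show that $b=c/2$. We need one lemma for each inequality.

The map $\Lie L\to W_1:x\mapsto xw$ has image $\mf n$, a direct summand for $\LG$. So there are
$\xi_1,\dots,\xi_c\in H^1(Y,\End E)$ such that the classes $\xi_iw\in H^1(W_1)$ are linearly
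independent. For $I\subset\{1,\dots,c\}$ let $\xi_I$ be the ordered product of the operators
$\xi_i$, $i\in I$, from Theorem \ref{thm:Psi}.d.

\begin{lem}\label{lem:xi}
The $2^c$ vectors $\xi_Iw^{\otimes c}\in H^*(W_1)^{\otimes c}$ are linearly independent.
\end{lem}
\begin{proof}
Let $|I|=r$. By the Leibniz rule, the component of $\xi_Iw^{\otimes c}$ in
$H^1(W_1)^{\otimes r}\otimes H^0(W_1)^{\otimes(c-r)}$ is
$\sum\pm\,\xi_{i_1}w\otimes\dots\otimes\xi_{i_r}w\otimes w^{\otimes(c-r)}$, summed over the
orderings of $I$. These components are linearly independent.
\end{proof}

Let $x_0:W_1\to\C$ be the first coordinate. We denote the induced operation
$C_{W_1}\to C_\C\to\id$ by $x$. Choose an $L$-linear map $f:\Sym^eW_1\to W_2$ such that the
equations $x_0=1$, $f=0$ define $Lw$ as a scheme. For $j\geq e$ we consider the following
operations on $C_{W_1}^j$, all of which kill $w^{\otimes j}$:
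\begin{enumerate}[(i)]
\item the identity minus a permutation;
\item the cup product of the first $e$ factors, followed by $f$;
\item on the first factor, $x_0:C_{W_1}\to C_\C$ minus the composite of $x$ with the unit.
\end{enumerate}
Let $\mr{Sol}_j\subset H^*(W_1)^{\otimes j}$ be their common kernel.

\begin{lem}\label{lem:sol}
Fix $i$. For large $j$, the image of $\mr{Sol}_j$ in $H^*(W_1)^{\otimes i}$ under
$\id^{\otimes i}\otimes x^{\otimes(j-i)}$ has dimension at most $2^c$ and lies in degrees
$\leq c$.
\end{lem}
\begin{proof}
Let $B=\bigoplus_jB_j$ be the free graded-commutative algebra on the dual of $H^*(W_1)$, where
$j$ is the polynomial degree. We regard $x$ as an element of $B_1$. The transposes of (ii) and
(iii) generate a homogeneous ideal $\mf a$, and $\mr{Sol}_j$ is dual to $B_j/\mf a_j$. The map
in the lemma is the transpose of the multiplication $x^{j-i}:B_i\to B_j/\mf a_j$. For large $j$
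this has the same kernel as the map from $B_i$ to $\mc A=B/(\mf a,x-1)$. So it suffices to show
that $\mc A$ is generated by $c$ elements of cohomological degree $-1$.

Let $\zeta=\zeta_0+\zeta_1+\zeta_2$ be the tautological element, with
$\zeta_r\in H^r(W_1)\otimes\mc A$. Its coordinates generate $\mc A$, and it satisfies
\[
x_0(\zeta)=1,\qquad f(\zeta\cup\dots\cup\zeta)=0 .
\]
We separate these equations according to $H^0$, $H^1$ and $H^2$.

The first part says that $\zeta_0$ is an $\LG$-fixed point of $Lw$. By \eqref{eq:norm},
$\zeta_0=w$. The map $\lambda=(x_0,\mr df_w):W_1\to\C\oplus W_2$ is $\LG$-linear with kernel
$\mf n$. By complete reducibility, its kernel on $H^r(W_1)$ is $H^r(\mf n)$.

The second part says that $\lambda(\zeta_1)=0$, so $\zeta_1\in H^1(\mf n)\otimes\mc A$. The third
part expresses $\lambda(\zeta_2)$ quadratically in $\zeta_1$. As $H^2(\mf n)=0$, that determines
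$\zeta_2$. Thus the $c$ coordinates of $\zeta_1$ generate $\mc A$.
\end{proof}

The degree zero part of $U^j(E)$ is a line. Hence, in any decomposition of $U^jP$ into shifted
simple perverse sheaves, $u^{\otimes j}$ lies in the image under $\Psi_E$ of a single summand.
We say that this summand \emph{carries} $u^{\otimes j}$. Its degree is the level of
$(U^j,u^{\otimes j})$.

\begin{thm}\label{thm:level}
Let $E\in\mc Z$ and $j\geq1$.
\enuma{
\item The summand $\F_j[-b_j]$ of $U^jP$ that carries $u^{\otimes j}$ has degree $b_j=c/2$.
\item There is an isomorphism $\F_j\to\F_1$ which sends $u^{\otimes j}$ to $u$.
\item The vectors $\xi_Iu$ form a basis of $\Psi_E(\F_1)[-c/2]$.
}
\end{thm}
\begin{proof}
Operations commute with the $\xi_i$. So by Lemmas \ref{lem:U}.c and \ref{lem:xi}, the vectors
$\xi_Iu^{\otimes j}$ are linearly independent. They lie in $\Psi_E(\F_j)[-b_j]$, which therefore
has a nonzero part of degree $c$. Its lowest degree is 0, so by symmetry its highest degree is
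$2b_j$. Thus
\begin{equation}\label{eq:lower}
c/2\leq b_j\leq b\quad\text{and}\quad\dim\Psi_E(\F_j)\geq2^c .
\end{equation}

By Lemma \ref{lem:U}.b there is a $j_0$ with $b_{j_0}=b$. Then $\Fil_{b-1}U^{j_0}(E)$ lies in
positive degrees. Let $(U',u')$ be the $j_0N$-th power of $(U,u)$. By (F3) and the permutation
symmetry
\[
\Fil_{b-1}U'(E)\subset\big(\Fil_{b-1}U^{j_0}(E)\big)^{\otimes N},
\]
which lies in degrees $\geq N$. If $\Fil_{b-1}U'(E)$ were nonzero, then by (F2) it would contain
a nonzero class of degree $\leq b-1<N$. So it is zero, and (F3) gives
\[
\Fil_{b-1}(TU')(E)=0\qquad\text{for every admissible functor }T.
\]
Consequently
\begin{equation}\label{eq:rigid}
\Fil_b(TU')(E)=\Psi_E\big({}^pH^b(TU'P)\big)[-b],
\end{equation}
compatibly with all operations between functors of the form $TU'$.

By Lemma \ref{lem:U} there are operations $\alpha:C_{W_1}^i\to U'$ and $\beta:U'\to\id$ with
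$\alpha(w^{\otimes i})=u'$ and $\beta(u')=1$. Take $j$ as in Lemma \ref{lem:sol}. On
$C_{W_1}^jU'$ we consider the operations (i), (ii), (iii), and in addition the difference of
\[
x^{\otimes j}\otimes\id_{U'}\quad\text{and}\quad\alpha\otimes x^{\otimes(j-i)}\otimes\beta .
\]
They all kill $w^{\otimes j}\otimes u'$, and their targets have the form $TU'$. Let $\mc K_0$ be
their common kernel on the semisimple perverse sheaf ${}^pH^b(C_{W_1}^jU'P)$.

By \eqref{eq:rigid}, $\Psi_E(\mc K_0)[-b]$ is their common kernel on $\Fil_b$. It is contained
in $\mr{Sol}_j\otimes U'(E)$. It contains $w^{\otimes j}\otimes u'$, because by the maximality
of $b$ this class lies in $\Fil_b$.

Let $\mc K_1\subset{}^pH^b(U'P)$ be the image of $\mc K_0$ under $x^{\otimes j}\otimes\id_{U'}$.
Then $\Psi_E(\mc K_1)[-b]$ contains $u'$, which has degree 0. This space is also the image of
$\Psi_E(\mc K_0)[-b]$ under $\alpha\otimes x^{\otimes(j-i)}\otimes\beta$. By Lemma \ref{lem:sol}
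it has dimension at most $2^c$ and lies in degrees $\leq c$. But $\mc K_1$ is pure and perverse,
so those degrees are symmetric about $b$. Hence $2b\leq c$, and with \eqref{eq:lower} we
obtain (a).

Lemma \ref{lem:U}.c provides an operation $U^j\to U$ with $u^{\otimes j}\mapsto u$. By (a) it
induces a nonzero morphism of simple perverse sheaves $\F_j\to\F_1$, which proves (b). The
constituent that carries $u'$ occurs in $\mc K_1$, so $\dim\Psi_E(\F_1)\leq2^c$. That gives (c).
\end{proof}

\section{Computation of the number of parameters}

\subsection{Components}\label{par:comp}\ 

For $E\in\mc Z$ we denote the sheaf $\F_1$ from Theorem \ref{thm:level} by $\F(E)$. It is the
unique simple subobject $\F$ of ${}^pH^{c/2}(UP)$ with $\Psi_E^{-c/2}(\F)\neq0$. We call the
sheaves $\F(E)$ \emph{components}. Since $U$ does not depend on $E$, there are only finitely
many of them. The map $E\mapsto\F(E)$ commutes with Frobenius. A component that is stable under
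$\Fr^n$ is defined over $k_n$, and we twist it to weight 0.

\begin{prop}\label{prop:supp}
Let $\F$ be a component.
\enuma{
\item For $E\in\mc I$, we have $\Psi_E(\F)\neq0$ if and only if $E\in\mc Z$ and $\F(E)=\F$.
\item Let $W$ be a representation of $L$, let $v\in W^{\LG}$ and $y\in Y(k)$. There is a
morphism $\F\to D_W\F$ which for all $E$ as in (a) induces $\theta\mapsto v_y\otimes\theta$ on
$\Psi_E$. Here $v_y\in W_{E,y}$ is the value of $v\in H^0(W)$.
}
\end{prop}
\begin{proof}
Write $\F=\F(E_0)$. By Lemma \ref{lem:U}.b some operation $U^j\to C_WU$ sends $u^{\otimes j}$ to
$v\otimes u$. With Theorem \ref{thm:level}.b we form the composite
\[
\F[-c/2]\cong\F_j[-c/2]\to U^jP\to C_WUP\to C_W\F[-c/2].
\]
It gives a morphism $\iota_v:\F\to C_W\F$ with $\Psi_{E_0}(\iota_v)(u)=v\otimes u$.

We claim that every morphism $\F\to C_W\F$ which kills $u$ at $E_0$ is null. Its components
can only go to constituents of degree $\leq0$, and those of negative degree are null by Lemma
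\ref{lem:exact}. The component in degree 0 is either zero or split injective, because $\F$ is
simple. As it kills $u$, it is zero.

It follows that, up to null morphisms, $\iota_v$ is linear in $v$, natural in $W$ and
multiplicative for cup products, and that $\iota_1$ is the unit.

Now let $E\in\mc I$ be such that $M=\Psi_E(\F)$ is nonzero. We choose $y\in Y(k)$ and a frame
at $y$. Restricting $\iota_v$ to $y$ gives a morphism $\iota_{v,y}:\F\to D_W\F$, and hence a
map $M\to W\otimes M$ of degree 0. The coordinate ring $\C[\mc O]$ is spanned by the matrix
coefficients $h\mapsto\lambda(hv)$. By the above, sending such a function to
$(\lambda\otimes1)\circ\Psi_E(\iota_{v,y})$ defines a unital algebra homomorphism
\[
\mu_E:\C[\mc O]\to\End(M).
\]
It is invariant under $\rho_E(\tilde\Gamma)$, because restriction to $y$ maps $H^*(W)$ into the
invariants of $\rho_E$.

Let $\theta$ be a common eigenvector of $\mu_E$ in the lowest degree of $M$. Its eigenvalue is a
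point $z_E\in\mc O$ fixed by $\rho_E$. So $E$ has the form \eqref{eq:E} for a dense parameter
$\sigma$, and $z_E$ is the only fixed point.

A $J_y$-invariant function $f\in\C[\mc O]$ is a sum of matrix coefficients with $J_y$-invariant
$\lambda$. Each such $\lambda$ defines a morphism $D_W\F\to\F$. So $\mu_E(f)$ comes from an
endomorphism of $\F$, that is, from a scalar that does not depend on $E$. Hence
$f(z_E)=f(z_{E_0})$, and $z_E$ lies in the $J_y$-orbit of $z_{E_0}$. This holds for all
$y\in Y(k)$. By \eqref{eq:type}, $\sigma$ has type $\tau$, so $E\in\mc Z$.

Since $\theta$ has lowest degree, $\Psi_E(\iota_w)(\theta)$ lies in $H^0(W_1)\otimes M$, so it
equals $w\otimes\theta$. Iterating, we get a morphism $\F\to C_{W_1}^c\F$ that sends $\theta$ to
$w^{\otimes c}\otimes\theta$. The Leibniz rule and Lemma \ref{lem:xi} show that
$\xi_1\cdots\xi_c\theta\neq0$. By symmetry, $\theta$ has degree $\leq-c/2$. On the other hand
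$M[-c/2]$ is a summand of $U(E)$, which lies in degrees $\geq0$. So $\theta$ has degree $-c/2$,
and $\F=\F(E)$. This proves (a).

The maps $\Psi_E(\iota_{v,y})$ and $v_y\otimes\id$ agree on $\theta$, and both commute with the
$\xi_i$. By Theorem \ref{thm:level}.c they are equal, which proves (b).
\end{proof}

\subsection{Prescribed inertial types}\label{par:A}\ 

\begin{thm}\label{thm:count}
Let $\F$ be a component that is stable under $\Fr^n$. The number of $E\in\mc Z\cap\mc I_n$ with
$\F(E)=\F$ is $Q^{g_Y+d/2}\big(1+O(Q^{-1/2})\big)$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:supp}.a, $\widehat\F$ vanishes outside the set in question. For $E$ in
that set, $\Psi_E(\F)$ is pure of dimension $2^c$, and its lowest part is a line in degree
$-c/2$. So $|\widehat\F(E)|=Q^{c/4}(1+O(Q^{-1/2}))$, uniformly in $E$. With \eqref{eq:c} and
\eqref{eq:hat} this gives
\begin{equation}\label{eq:weight}
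|\widehat\F(E)|^2\,\nu(E)=Q^{-g_Y-d/2}\big(1+O(Q^{-1/2})\big).
\end{equation}
By Theorem \ref{thm:Pl} the sum of these numbers is $1+O(Q^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\kappa_n$ be the number of $\Fr^n$-stable components. It is periodic in $n$. For
$E\in\mc Z\cap\mc I_n$ the component $\F(E)$ is stable under $\Fr^n$, so $\kappa_n\geq1$ if
$\Phi_n(\tau)$ is nonempty. Now sum Theorem \ref{thm:count} over the stable components and apply
\eqref{eq:Pic}.
\end{proof}

\subsection{Prescribed local parameters}\label{par:B}\ 

We assume now that $Z_\tau=\prod_{s\in S}Z_{G^\vee}(\tau_s)$ is finite, and that $\mc Z$ is
nonempty. Choose $y_s\in Y(k)$ above $s$. An L-parameter $\phi_s$ that extends $\tau_s$ is
trivial on $SL_2(\C)$ and factors through $\Gamma_{y_s}\times\Z$, where $\Z$ is generated by the
Frobenius element at $y_s$. So the families $\phi=(\phi_s)$ correspond to the conjugacy classes
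of elements $h\in Z_\tau$.

The representation $\Ad\circ\phi_s$ has finite image and no inertia invariants. Its L-factors
are 1, so its $\gamma$-factor is an $\epsilon$-factor. Hence
\begin{equation}\label{eq:gamma}
\prod\nolimits_s|S_{\phi_s}|=|Z_{Z_\tau}(h)|,\qquad
|\gamma(0,\Ad\circ\phi_s,\psi)|=Q^{a(\Ad\circ\tau_s)/2}.
\end{equation}

Put $J=\prod_sJ_{y_s}$ and fix $z\in\prod_s\mc O^{\Gamma_{y_s}}$ of type $\tau$. We identify its
stabilizer in $J$ with $Z_\tau$. For $E\in\mc Z$, let $\mc T_E$ be the set of families of frames
at the $y_s$ in which the fixed point of $\rho_E$ becomes $z$. By \eqref{eq:type} it is a
$Z_\tau$-torsor. If $E\in\mc I_n$, then $\Fr^n$ acts on $\mc T_E$, and the resulting conjugacy
class in $Z_\tau$ is that of the local components of $\sigma$. For a representation $\rho$ of
$Z_\tau$ we write $\rho(E)=\mc T_E\times^{Z_\tau}\rho$.

\begin{lem}\label{lem:frame}
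Let $\F$ be a component that is stable under $\Fr^n$. There is an additive functor
$\rho\mapsto\F_\rho$, from representations of $Z_\tau$ to pure perverse sheaves over $k_n$
without null constituents, such that:
\enuma{
\item $\Psi_E(\F_\rho)=\rho(E)\otimes\Psi_E(\F)$ if $\F(E)=\F$, and $\Psi_E(\F_\rho)=0$ for all
other $E\in\mc I$;
\item for the algebra $\rho$ of functions on $Z_\tau$, the space $\Hom(\F,\F_\rho)$ is the
algebra of functions on a finite set $\mc T_\F$, with commuting actions of $Z_\tau$ and $\Fr^n$;
\item for $E\in\mc Z\cap\mc I_n$ with $\F(E)=\F$, there is an equivariant surjection
$\mc T_E\to\mc T_\F$.
}
\end{lem}
\begin{proof}
A representation $R$ of $J$ defines a functor $D_R$ at the points above $S$. Let $\F_R$ be the
sum of the non-null constituents of ${}^pH^0(D_R\F)$. By Lemma \ref{lem:exact} it satisfies (a),
for the restriction of $R$ to $Z_\tau$.

Let $r\in R$ be fixed by $Z_\tau$. The orbit $Jz$ is closed in $\mc O^S$, so the equivariant map
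$Jz\to R$ with $z\mapsto r$ extends to a $J$-equivariant regular map $\mc O^S\to R$. Any such
map has the form $(x_s\LG)_s\mapsto\lambda(\bigotimes_sx_sv_s)$, with $v_s\in W_s^{\LG}$ and a
$J$-linear $\lambda:\bigotimes_sW_s\to R$. So Proposition \ref{prop:supp}.b yields a morphism
$\F\to D_R\F$ that induces $\theta\mapsto r\otimes\theta$ on every $\Psi_E$.

We apply this to $\Hom(R,R')$. It shows that every $Z_\tau$-linear map $f:R\to R'$ gives a
morphism $\F_R\to\F_{R'}$ that induces $f\otimes\id$. Morphisms between semisimple perverse
sheaves without null constituents are determined by their images under the $\Psi_E$. So these
morphisms respect composition and commute with $\Fr^n$. Every representation of $Z_\tau$ is a
summand of a representation of $J$. Taking images of idempotents, we obtain the functor and (a).

Evaluation on the lowest line of $\Psi_E(\F)$ gives a map $\Hom(\F,\F_\rho)\to\rho(E)$. It is
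injective, since $\F$ is simple. Composition of Hecke functors defines products
\[
\Hom(\F,\F_\rho)\otimes\Hom(\F,\F_{\rho'})\to\Hom(\F,\F_{\rho\otimes\rho'}).
\]
They commute with $\Fr^n$, and evaluation turns them into tensor products. For $\rho$ as in (b),
$\Hom(\F,\F_\rho)$ thus becomes an algebra, on which $Z_\tau$ and $\Fr^n$ act by automorphisms.
Evaluation embeds it as a unital subalgebra in the functions on $\mc T_E$. Its spectrum
$\mc T_\F$ satisfies (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\F$ be a $\Fr^n$-stable component. We apply Theorem \ref{thm:Pl} to $\F$ and $\F_\rho$.
With \eqref{eq:weight} and Theorem \ref{thm:count} we find
\[
Q^{-g_Y-d/2}\sum_{E\in\mc Z\cap\mc I_n,\ \F(E)=\F}\tr\big(\Fr^{-n}\,|\,\rho(E)\big)
=\tr\big(\Fr^{-n}\,|\,\Hom(\F,\F_\rho)\big)+O(Q^{-1/2}).
\]
By linearity this remains valid when $\Fr^{-n}$ is composed with an endomorphism of $\rho$. We
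take for $\rho$ the functions on $Z_\tau$, and for the endomorphism the translation by the
element $h$ attached to $\phi$.

Both traces now count the points at which $\Fr^n$ acts as $h$. On $\mc T_E$ there are
$|Z_{Z_\tau}(h)|$ such points if $\sigma$ has local components $\phi$, and none otherwise. Let
$\kappa_n(\phi)$ be the total number of such points in the sets $\mc T_\F$, as $\F$ runs over
the stable components. It is at most $|Z_\tau|$ times the number of components. By Lemma
\ref{lem:frame}.c it is positive as soon as one $\sigma\in\Phi_n(\tau)$ has local components
$\phi$.

We sum over $\F$ and divide by the number of characters $\chi$, as in \eqref{eq:Pic}. The number
of $\sigma\in\Phi_n(\tau)$ with local components $\phi$ comes out as
\[
\big(\kappa_n(\phi)+O(Q^{-1/2})\big)\,Q^{d/2}\,|Z_{Z_\tau}(h)|^{-1}.
\]
By \eqref{eq:gamma} this is the asserted expression.
\end{proof}

\appendix
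\section{Self-extensions of Hecke eigensheaves}

Here we prove Theorem \ref{thm:Psi}. We fix $E\in\mc I_n$ and abbreviate $A=A_E|_\B$ and
$\Lambda=\Ext^*(A,A)$. Lysenko \cite{Lys} determined $\Lambda$ under a condition on the
reduction of $E$ modulo $\ell$. We need all $E$, so we give a separate argument.

\subsection{Purity}\ 

\begin{lem}\label{lem:P}
The space $\Psi_E(P)$ is one-dimensional.
\end{lem}
\begin{proof}
Up to a shift it is dual to $H_c^*(\B,A\otimes P)$. Let $\mc M\not\cong\mc M_0$ be a
specialization of $\mc M_0$. Its Harder--Narasimhan polygon lies on or above that of $\mc M_0$.
If the polygons were equal, $\mc M$ would be an iterated extension of the $\omega^i$. Then
$\dim\mr{Aut}\,\mc M\leq\dim\mr{Aut}\,\mc M_0$, which is impossible for a proper specialization.

So the polygon of $\mc M$ is strictly higher, and two consecutive slopes of $\mc M$ differ by
more than $2g_Y-2$. By Serre duality and Theorem \ref{thm:FGV}.b, the stalk of $A$ at $\mc M$ is
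zero. Hence only the locally closed substack $\mf X\subset\B$ with the single point $\mc M_0$
contributes, and we must compute $H_c^*(\mf X,A)$.

As $\Hom(\omega^{m-1},\mc M_0)$ is a line, $\mf X$ is also the stack of pairs
$(\omega^{m-1}\hookrightarrow\mc M)$ with $\mc M\cong\mc M_0$. In our degree, Laumon's complex is
the direct image with compact supports of an Artin--Schreier sheaf. That sheaf lives on the
stack of bundles with a full flag whose quotients are identified with
$\omega^{m-1},\dots,\omega,\mc O$, and it is pulled back along the sum of the extension classes.

On $\mc M_0$ the only such flag is the Harder--Narasimhan flag, whose extension classes vanish.
The group $\mr{Aut}\,\mc M_0$ permutes the identifications transitively, with a connected
unipotent stabilizer. By Theorem \ref{thm:FGV}.c, $H^*_c(\mf X,A)$ is a shift of the compactly
supported cohomology of the classifying stack of that stabilizer. So it has dimension one.
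\end{proof}

Next we recall the Rankin--Selberg computation \cite[\S 0.3]{Lys}. Put
$p(t)=\det(1-t\,\Fr^n\,|\,H^1(Y,\End E))$, so that $p(1)=Q^Np(Q^{-1})$. For large $\delta$, the
coefficient of $t^\delta$ in $L(\End E,t)$ is $p(1)(Q^{\delta+1-N}-1)/(Q-1)$. Up to a power of
$Q$, it equals the squared norm of the cusp form on the stack of pairs
$(\omega^{m-1}\hookrightarrow\mc M)$ over $\B^\delta$. Every $\mc M$ in the support of that form
has $Q^{\delta+1-N}-1$ nonzero maps from $\omega^{m-1}$.

For $m\mid\delta$ we can identify $\B^\delta$ with $\B$, by twisting with a multiple of $y_0$.
So $\|t_A\|^2=Q^ep(Q^{-1})$, with an exponent $e$ that is unchanged when $n$ is replaced by a
multiple. By \eqref{eq:orth}, $e=0$. This proves Theorem \ref{thm:Psi}.c.

Fix a multiple $r\geq2N$ of $m$. Let $\Av$ be the $r$-th symmetric power of $H_{V,E^\vee}$,
shifted by $[r](r/2)$ and followed by the twist that brings us back to $\B$. This is the
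averaging functor of \cite{FGV,Gai1}.

\begin{lem}\label{lem:Av}
For pure perverse $\F$, all constituents of $\Av(\F)$ are isomorphic to $A$.
\end{lem}
\begin{proof}
Up to a nonzero factor, the eigenvalue of $\Av$ at a rank $m$ Weil local system $E'$ is the
coefficient of $t^r$ in $L(E'\otimes E^\vee,t)$. Unless $E'$ is geometrically isomorphic to $E$,
this L-function is a polynomial of degree $2N-2<r$. By the spectral decomposition and
multiplicity one, $\Av$ maps every finitely supported function to a multiple of $t_A$. The same
follows for all functions, because each value of the image depends on only finitely many values
of the input.

Hence $A\boxtimes\Av(\F)$ and $\Av(\F)\boxtimes A$ have the same trace functions over all finite
extensions of a common field of definition. Both are pure, so they have the same constituents.
That implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Psi}.a,b]
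Write ${}^pH^i(\Av\,\F)=M^i_\F\otimes A$. The space $M_\F^i$ is pure of weight $i$, and
$\dim M^i_\F=\dim M^{-i}_\F$ by \eqref{eq:HL}. By \eqref{eq:PsiH}
\begin{equation}\label{eq:Av}
\Psi_E(\Av\,\F)=\Sym^r\big(H^*(Y,\End E)\big)[r](r/2)\otimes\Psi_E(\F),
\end{equation}
up to a twist of weight 0. As $\Av(\F)$ splits, the left hand side has a Frobenius-stable
filtration with quotients $M^i_\F[-i]\otimes\Lambda[N](N/2)$.

First take $\F=P$. By Lemma \ref{lem:P}, \eqref{eq:Av} is nonzero, finite dimensional and pure
of some weight. Since $\Lambda^0$ has weight 0, it follows that $\Lambda$ is finite dimensional
and that $\Lambda^i$ is pure of weight $i$. Now
$\|t_A\|^2=\sum_i(-1)^i\tr(\Fr^{-n}|\Lambda^i)$, so Theorem \ref{thm:Psi}.c gives
\begin{equation}\label{eq:Lambda}
\dim\Lambda^i=\tbinom{2N}{i}.
\end{equation}

For general $\F$ we conclude from \eqref{eq:Av} that $\Psi_E(\F)$ is finite dimensional and
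pure. The Poincar\'e polynomial of $\Sym^rH^*(Y,\End E)$ is
$(1+t)^{2N}(1+t^2+\dots+t^{2(r-N)})$. With \eqref{eq:Lambda} we obtain
\[
\sum\nolimits_i\dim(M_\F^i)\,t^i=\big(t^{N-r}+t^{N-r+2}+\dots+t^{r-N}\big)
\sum\nolimits_i\dim\Psi^i_E(\F)\,t^i .
\]
So the last sum is invariant under $t\mapsto t^{-1}$. It has no terms with $i<-N$, because
perverse sheaves have no negative extensions. That proves (b). With Lemma \ref{lem:P}, the
symmetry also gives (a).
\end{proof}

\subsection{Relation with deformations}\ 

\begin{proof}[Proof of Theorem \ref{thm:Psi}.d]
Let $\alpha\in\Ext^1(A_E,A_E)$, on some $\B^\delta$. Both $A_E$ and $E$ are simple, so by the
K\"unneth formula
\[
H_V(\alpha)=\alpha^+\boxtimes1+1\boxtimes\xi(\alpha),\qquad
H_{V^*}(\alpha)=\alpha^-\boxtimes1+1\boxtimes\xi^*(\alpha).
\]
Here $\alpha^\pm$ are self-extensions of $A_E$ on the adjacent stacks $\B^{\delta\pm1}$, while
$\xi(\alpha)\in H^1(Y,\End E)$ and $\xi^*(\alpha)\in H^1(Y,\End E^\vee)$.

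Hecke functors at two points commute. Comparing K\"unneth components on $Y^2$, we see that $\xi$
and $\xi^*$ take the same values on $\alpha^\pm$ as on $\alpha$. We restrict to the diagonal and
use naturality for $\C\to V\otimes V^*$. That shows that $(\alpha^+)^-=\alpha$, and that
$\xi^*(\alpha)$ is minus the transpose of $\xi(\alpha)$. Hence
\begin{equation}\label{eq:Leib}
H_W(\alpha)=\alpha\boxtimes1+1\boxtimes\mr dW\Big(\sum\nolimits_{i\in I}\mr{pr}_i^*\,\xi(\alpha)\Big)
\end{equation}
for $W=\End V$. This formula passes to tensor products and to summands, so it holds for all
representations $W$ of $PGL(V)^I$.

We let $\alpha\in\Lambda^1$ act on $\Psi_E$ by composition. By \eqref{eq:Leib} for $W^*$, it acts
on \eqref{eq:PsiH} by the Leibniz rule for $\xi(\alpha)$, up to a universal sign that we absorb
in $\xi$. It remains to show that $\xi:\Lambda^1\to H^1(Y,\End E)$ is bijective. By
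\eqref{eq:Lambda} both sides have dimension $2N$, so injectivity suffices.

Suppose that $\xi(\alpha)=0$. Then every composite of the functors $H_V$ and $H_{V^*}$ sends
$\alpha$ to a class of the form $\tilde\alpha\boxtimes1$. So $\alpha$ acts on \eqref{eq:Av}
through the factor $\Psi_E(\F)$ only. For $\F=P$ that factor is one-dimensional, and $\alpha$
acts as zero. But $\Psi_E(\Av\,P)$ is a nonzero free $\Lambda$-module, by Lemma \ref{lem:Av}.
Therefore $\alpha=0$.
\end{proof}

\begin{thebibliography}{MoWa2}

\bibitem[Ana]{Ana} Anantha Krishna B,
``The formal degree conjecture for groups over local function fields'',
arXiv:2605.26031, 2026

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne,
``Faisceaux pervers'', Ast\'erisque {\bf 100} (1982)

\bibitem[Beu1]{Beu1} R. Beuzart-Plessis,
``Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and
formal degree conjectures for unitary groups'', Invent. Math. {\bf 225} (2021)

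\bibitem[Beu2]{Beu2} R. Beuzart-Plessis,
``The Hiraga--Ichino--Ikeda conjecture on formal degrees for classical groups'',
arXiv:2508.08470, 2025

\bibitem[Del]{Del} P. Deligne,
``Comptage de faisceaux $\ell$-adiques'', Ast\'erisque {\bf 369} (2015)

\bibitem[DeFl]{DeFl} P. Deligne, Y.Z. Flicker,
``Counting local systems with principal unipotent local monodromy'',
Ann. Math. {\bf 178} (2013)

\bibitem[Dri]{Dri} V.G. Drinfeld,
``Number of two-dimensional irreducible representations of the fundamental group of a curve
over a finite field'', Funct. Anal. Appl. {\bf 15} (1981)

\bibitem[FOS]{FOS} Y. Feng, E. Opdam, M. Solleveld,
``On formal degrees of unipotent representations'', arXiv:1910.07198, 2019

\bibitem[FFK]{FFK} A. Forey, J. Fres\'an, E. Kowalski,
``Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and
equidistribution'', arXiv:2109.11961, 2021

\bibitem[FGKV]{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen,
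``Geometric realization of Whittaker functions and the Langlands conjecture'',
J. Amer. Math. Soc. {\bf 11} (1998)

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen,
``On the geometric Langlands conjecture'', J. Amer. Math. Soc. {\bf 15} (2002)

\bibitem[Gai1]{Gai1} D. Gaitsgory,
``On a vanishing conjecture appearing in the geometric Langlands correspondence'',
Ann. Math. {\bf 160} (2004)

\bibitem[Gai2]{Gai2} D. Gaitsgory,
``On de Jong's conjecture'', Israel J. Math. {\bf 157} (2007)

\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin,
``Tempered vs generic automorphic functions and the canonical filtration on automorphic
functions'', arXiv:2603.26925, 2026

\bibitem[Gro]{Gro} B.H. Gross,
``Irreducible cuspidal representations with prescribed local behavior'',
Amer. J. Math. {\bf 133} (2011)

\bibitem[GrRe]{GrRe} B.H. Gross, M. Reeder,
``Arithmetic invariants of discrete Langlands parameters'', Duke Math. J. {\bf 154} (2010)

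\bibitem[HNY]{HNY} J. Heinloth, B.C. Ng\^o, Z. Yun,
``Kloosterman sheaves for reductive groups'', Ann. Math. {\bf 177} (2013)

\bibitem[HII]{HII} K. Hiraga, A. Ichino, T. Ikeda,
``Formal degrees and adjoint $\gamma$-factors'', with a correction,
J. Amer. Math. Soc. {\bf 21} (2008)

\bibitem[ILM]{ILM} A. Ichino, E. Lapid, Z. Mao,
``On the formal degrees of square-integrable representations of odd special orthogonal and
metaplectic groups'', Duke Math. J. {\bf 166} (2017)

\bibitem[Iso]{Iso}
``A Lefschetz fixed-point formula for moduli of isocrystals'', arXiv:2612.37293, 2026

\bibitem[Kat1]{Kat1} N.M. Katz,
\emph{Moments, monodromy, and perversity}, Annals of Mathematics Studies {\bf 159}, 2005

\bibitem[Kat2]{Kat2} N.M. Katz,
\emph{Convolution and equidistribution}, Annals of Mathematics Studies {\bf 180}, 2012

\bibitem[Laf]{Laf} L. Lafforgue,
``Chtoucas de Drinfeld et correspondance de Langlands'', Invent. Math. {\bf 147} (2002)

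\bibitem[Lun]{Lun} D. Luna,
``Adh\'erences d'orbite et invariants'', Invent. Math. {\bf 29} (1975)

\bibitem[Lus]{Lus} G. Lusztig,
``Cells in affine Weyl groups and tensor categories'', Adv. Math. {\bf 129} (1997)

\bibitem[Lys]{Lys} S. Lysenko,
``Global geometrised Rankin--Selberg method for $GL(n)$'', arXiv:math/0108208, 2001

\bibitem[MiVi]{MiVi} I. Mirkovi\'c, K. Vilonen,
``Geometric Langlands duality and representations of algebraic groups over commutative rings'',
Ann. Math. {\bf 166} (2007)

\bibitem[MoWa1]{MoWa1} C. M{\oe}glin, J.-L. Waldspurger,
``Le spectre r\'esiduel de $GL(n)$'', Ann. Sci. \'Ecole Norm. Sup. {\bf 22} (1989)

\bibitem[MoWa2]{MoWa2} C. M{\oe}glin, J.-L. Waldspurger,
\emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995

\bibitem[Oha]{Oha} K. Ohara,
``On the formal degree conjecture for non-singular supercuspidal representations'',
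arXiv:2106.00878, 2021

\bibitem[PRV]{PRV} K.R. Parthasarathy, R. Ranga Rao, V.S. Varadarajan,
``Representations of complex semi-simple Lie groups and Lie algebras'',
Ann. Math. {\bf 85} (1967)

\bibitem[Ric]{Ric} G. Ricci,
``Formal degree of principal series of quasi-split groups'', arXiv:2604.14823, 2026

\bibitem[Sch]{Sch} D. Schwein,
``Formal degree of regular supercuspidals'', arXiv:2101.00658, 2021

\bibitem[Sun1]{Sun1} S. Sun,
``Decomposition theorem for perverse sheaves on Artin stacks over finite fields'',
Duke Math. J. {\bf 161} (2012)

\bibitem[Sun2]{Sun2} S. Sun,
``L-series of Artin stacks over finite fields'', Algebra Number Theory {\bf 6} (2012)

\bibitem[Tak]{Tak} Y. Takanashi,
``On the Hiraga--Ichino--Ikeda conjecture on formal degrees for $G_2$'',
arXiv:2609.19430, 2026

\bibitem[Yu1]{Yu1} H. Yu,
``Comptage des syst\`emes locaux $\ell$-adiques sur une courbe'', Ann. Math. {\bf 197} (2023)

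\bibitem[Yu2]{Yu2} H. Yu,
``Rank 2 $\ell$-adic local systems and Higgs bundles over a curve'', arXiv:2301.13157, 2023

\bibitem[Yu3]{Yu3} H. Yu,
``$\ell$-adic local systems and Higgs bundles: the generic case'', arXiv:2304.06637, 2023

\end{thebibliography}
\end{document}
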